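\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\E}{\mathcal E}

\begin{document}

\title{Formation of physical vacuum for compressible Euler equations\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The theory of the physical vacuum deals with gases that have a vacuum boundary from the start. We show that the isentropic Euler equations in $\R^d$ can create one. For $d\geq5$ and $\gamma>1+2/(d-2\sqrt d)$, we find data of arbitrarily high regularity, with positive density and at rest outside a ball, whose solution implodes and then opens a vacuum ball with a physical vacuum boundary. For every $\gamma>1$ and all large $d$, we prove that cavitation cannot be avoided: every radial entropy continuation of these flows has a cavity, and for a second family of data the only bounded admissible weak solution, radial or not, cavitates without any shock.
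\end{abstract}

\section{Introduction}

The motion of an isentropic polytropic gas in $\R^d$ is governed by
\begin{equation}\label{euler}
\begin{split}
\rho_t+\dv(\rho u)&=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla p&=0,
\end{split}
\end{equation}
where $\rho\geq0$ is the density, $u$ is the velocity, and $p=\rho^\gamma/\gamma$ with $\gamma>1$. The sound speed is $c=\rho^{(\gamma-1)/2}$. A boundary between gas and vacuum is called \textbf{physical} if
\begin{equation}\label{pv}
0<\Big|\frac{\partial c^2}{\partial n}\Big|<\infty
\end{equation}
on it, so that it moves with finite, nonzero normal acceleration \cite{Liu,LY}.

Jang and Masmoudi \cite{JM1} proved local well-posedness under \eqref{pv} in one dimension, and asked about the behavior of the solution and of its vacuum boundary for later times. The local theory is now available in several dimensions \cite{CS,JM2,IT}, and global solutions are known near expanding motions \cite{HJ} and, with damping, near the Barenblatt flow \cite{LZ}. In all of these works the vacuum region is part of the data, and it keeps its topology. This leaves a basic question: can the equations themselves produce a vacuum region, and the singularity \eqref{pv}, out of a smooth gas of positive density with no walls and no forces?

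We first recall what is known about the appearance of vacuum. In one dimension, the expectation going back to Liu and Smoller \cite{LS} is that vacuum does not occur unless the data contain it or open it instantly. For classical solutions with bounded data and gradients the density stays above $C/(1+t)$ \cite{Chen}. In several dimensions, cavities do open from data that are discontinuous at the origin, such as a fast enough radial outflow; see Zhang and Zheng \cite{ZZ} and Chen and Lai \cite{CL}. The self-similar cavities of Hunter \cite{Hunter} and Lazarus \cite{Laz}, and the hollow profiles of Kim \cite{Kim}, are present in the data.

Along a particle path of a Lipschitz solution the density cannot reach zero, so a cavity can only open at or after a singularity. The natural candidates are the focusing singularities introduced by Guderley \cite{Gud}. The converging shock has been continued past its collapse by Jang, Liu and Schrecker \cite{JLS}; the reflected flow has zero density at one point, but no cavity. Other continuations, also without a cavity, are given in \cite{JT,JJ} and by Chen, Cialdea, Shkoller and Vicol \cite{CCSV}. Smooth isentropic implosions were constructed by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1}; see also \cite{BCG}. It is pointed out in \cite{CCSV} that the implosions of \cite{MRRS1} had not been continued past the singular time.

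In this article we answer the question affirmatively in high dimensions. We do not reach the physical dimensions $d=2,3$, for which it remains open. The next section gives the self-similar formulation and the precise statements.

\section{Formulation and Main result}

Throughout we write $r=|x|$ and
\[
\ell=\frac2{\gamma-1},\qquad c=\rho^{1/\ell},\qquad h=\frac{\ell c^2}2,\qquad H=\frac{\rho^\gamma}{\gamma(\gamma-1)}.
\]
For radial flows, $u$ also denotes the radial component of the velocity. Data are prescribed at a time $t=-T<0$, so that the singularity occurs at $t=0$. By \emph{non-vacuum data of class $C^k$} we mean radial $(\rho_0,u_0)\in C^k(\R^d)$ with $\rho_0>0$ everywhere and $(\rho_0,u_0)=(1,0)$ outside a ball. An \emph{admissible weak solution} satisfies \eqref{euler} and
\begin{equation}\label{energy}
\partial_t\big(\tfrac12\rho|u|^2+H\big)+\dv\big[\big(\tfrac12\rho|u|^2+H+p\big)u\big]\leq0
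\end{equation}
in the sense of distributions, with the initial data included in the weak formulation. It is \emph{bounded} if $\rho,u\in L^\infty$.

For $\lambda\geq1$ and $t\neq0$ we look for solutions of the form
\begin{equation}\label{ansatz}
u=\frac r{\lambda t}\,w(\xi),\qquad c=\frac r{\lambda|t|}\,\sigma(\xi),\qquad \xi=\log\frac r{|t|^{1/\lambda}},
\end{equation}
with one profile $(w,\sigma)$ for $t<0$ and another for $t>0$. Set $y=1-w$. For both signs of $t$, the Euler equations become
\begin{equation}\label{ss}
\begin{split}
-yw'+\ell\sigma\sigma'&=-(w^2-\lambda w+\ell\sigma^2),\\
\sigma w'-\ell y\sigma'&=-\sigma\big((d+\ell)w-\ell\lambda\big).
\end{split}
\end{equation}
This is the system of \cite{MRRS1}, where $\lambda$ is called $r$. Where $\Delta\equiv y^2-\sigma^2\neq0$ it can be solved for the derivatives:
\begin{equation}\label{ode}
w'=-d(w-w_e)-\frac{yQ(w)}\Delta,\qquad \sigma'=-\sigma\Big(1+\frac{Q(w)}{\ell\Delta}\Big),
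\end{equation}
where
\[
w_e=\frac{\ell(\lambda-1)}d,\qquad Q(w)=w(\lambda-w)-d(w-w_e)(1-w).
\]
A state is \emph{supersonic} if $0<\sigma<y$, \emph{sonic} if $\sigma=y>0$, and \emph{subsonic} if $0<y<\sigma$. We always assume
\begin{equation}\label{range}
\ell<d-2\sqrt d,\qquad 1\leq\lambda<\lambda^*\equiv\frac{d+\ell}{\ell+\sqrt d}.
\end{equation}
The first condition is equivalent to $\lambda^*>2$. It means that $d\geq5$ and $\gamma>1+2/(d-2\sqrt d)$.

The flows that we construct have, at time $t=0$ and near the origin, the form
\begin{equation}\label{trace}
u=Ur^{1-\lambda},\qquad c=Cr^{1-\lambda},\qquad C>0.
\end{equation}
A \emph{self-similar continuation} of \eqref{trace} is an admissible weak solution on $(0,\infty)\times\R^d$ of the form \eqref{ansatz} with the following properties, for some $\xi_*\in[-\infty,\infty)$. The density vanishes for $\xi<\xi_*$. On $(\xi_*,\infty)$ the profile is piecewise $C^1$, with $\sigma>0$ and locally finitely many jumps. Finally, $e^{\lambda\xi}(w,\sigma)\to\lambda(U,C)$ as $\xi\to\infty$. The case $\xi_*=-\infty$ is that of a flow without a cavity.

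We also use a much larger class of continuations. Let $\mu$ be the probability measure on $[-1,1]$ proportional to $(1-s^2)^{(\ell-1)/2}ds$. The weak entropy pairs of \cite{LPT} are
\[
\eta=\rho\int\psi(u+\ell cs)\,d\mu(s),\qquad q=\rho\int(u+cs)\,\psi(u+\ell cs)\,d\mu(s).
\]
A \emph{radial entropy continuation} of a state given at $t=0$ is a pair $(\rho,u)$, locally bounded on $[0,T')\times(0,\infty)$ for some $T'>0$, with two properties. First, the enclosed mass $M(t,r)=\int_0^r\rho\,\tilde r^{d-1}d\tilde r$ is continuous on $[0,T')\times[0,\infty)$ and $M_t=-r^{d-1}\rho u$; thus no mass is created or stored at the origin. Second, for every convex $\psi\in C^1$,
\begin{equation}\label{ent}
(r^{d-1}\eta)_t+(r^{d-1}q)_r\leq(d-1)r^{d-2}\Big(q-u\eta-\rho uc\int s\,\psi'(u+\ell cs)\,d\mu\Big)
\end{equation}
in distributions on $[0,T')\times(0,\infty)$, the data at $t=0$ included. These are the usual entropy inequalities for radial flow; compare \cite{CP}.

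Our main results are the following.

\begin{theorem}\label{thm1}
Let $d\geq5$, $\gamma>1+2/(d-2\sqrt d)$, and let $k\geq1$ be an integer. There exist $\lambda\in(2,\lambda^*)$, $T>0$, non-vacuum data of class $C^k$, and a radial admissible weak solution on $[-T,T]\times\R^d$ with these data, such that:
\begin{enumerate}
\item[(i)] For $t<0$ the solution is $C^k$ and $\rho>0$. At $t=0$ it is given near the origin by \eqref{trace}, with $U>0$.
\item[(ii)] For $t>0$ the density vanishes exactly on the ball $r\leq a(t)=a_0t^{1/\lambda}$, where $a_0>0$. The functions $u$ and $c^2$ are analytic up to $r=a(t)$ from the side of the gas, and there
\[
u=\dot a(t),\qquad \partial_rc^2=-(\gamma-1)\ddot a(t)>0.
\]
The gas is smooth except on one expanding sphere, across which it either has a Lax shock or is continuous.
\item[(iii)] Every self-similar continuation of \eqref{trace} has a cavity of radius at least $(2\lambda Ut)^{1/\lambda}$.
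\end{enumerate}
If $(d,\gamma)$ is one of $(5,5)$, $(6,3)$, $(8,2)$, $(9,2)$, one can take $k=\infty$.
\end{theorem}

\begin{theorem}\label{thm2}
For every $\gamma>1$ there is $d_0(\gamma)$ such that the following hold for $d\geq d_0(\gamma)$.
\begin{enumerate}
\item[(i)] There are $T>0$ and non-vacuum data, of class $C^k$ for all $k<\frac{d-1}2$, for which \eqref{euler} has exactly one bounded admissible weak solution on $[-T,T]\times\R^d$. No symmetry is assumed in this assertion. The solution is continuous except at $(0,0)$, and $\rho>0$ for $t<0$. For $t>0$ the density vanishes exactly on a ball $r\leq a_0t$, with $a_0>0$.
\item[(ii)] For every finite $k$, the data in Theorem \ref{thm1} can be chosen so that every radial entropy continuation of the state at $t=0$ cavitates. More precisely, for each such continuation and each $b>0$ there is $t_b>0$ such that $\rho=0$ a.e.\ in $\{r<bt,\ 0<t<t_b\}$.
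\end{enumerate}
\end{theorem}

\begin{remark}\rm
In Theorem \ref{thm1} the data differ from a constant state by an element of $H^k$, with $k$ as large as we please. The theorem applies to $\gamma=5/3$ for $d\geq10$ and to $\gamma=7/5$ for $d\geq12$. In Theorem \ref{thm2}(i) the data are less regular and the vacuum boundary moves at constant speed. In exchange there is no implosion, no shock, and no choice of continuation.
\end{remark}

\begin{remark}\rm
The case $k=\infty$ uses the profiles of \cite{MRRS1}, whose existence rests on a nondegeneracy condition checked there numerically. Nothing else in this paper depends on them. These are the profiles behind the blow-up for the defocusing Schr\"odinger equation in \cite{MRRS2}, where the condition $\lambda>2$ arises for a different reason. Our result shows that, as Euler flows, they continue with a cavity.
\end{remark}

We make no claim about the stability of these flows, and we have not computed $d_0(\gamma)$. Both questions, and above all the dimensions $d\leq4$, deserve further study.

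The proof rests on the sign of the velocity at the singular time. One expects a focusing flow to end in inflow. However, the velocity potential satisfies $\phi_t=-h$ at the center, where $h\sim|t|^{2/\lambda-2}$. When $\lambda>2$ the potential is therefore driven to $-\infty$, and the gas reaches $t=0$ moving \emph{outward}. In self-similar variables this is expressed by the Bernoulli function
\begin{equation}\label{B}
B=y^2+\ell\sigma^2.
\end{equation}
Since $B-1=w^2-2w+\ell\sigma^2$, the first equation in \eqref{ss} gives
\begin{equation}\label{bern}
B'=2(1-B)+2(\lambda-2)w,\qquad \big(e^{\lambda\xi}(B-1)\big)'=(\lambda-2)e^{\lambda\xi}(w^2+\ell\sigma^2).
\end{equation}
This is a form of the equation for the phase in \cite{MRRS2}. For $\lambda>2$ we use it three times: to prove outflow, to exclude continuations without a cavity, and as a monotone coordinate in which the flow near the cavity can be matched to the outer flow. The second ingredient is that, for large $d$, a focusing wave can accelerate the gas beyond the escape speed $\ell c$. This leads to Theorem \ref{thm2}.

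The paper is organized as follows. Section \ref{s3} collects facts about \eqref{ode} and about shocks. In Section \ref{s4} we construct the flows for $t<0$ and show that they end in outflow. Section \ref{s5} continues them to $t>0$. In Section \ref{s6} we prove Theorem \ref{thm1} and Theorem \ref{thm2}(i). Section \ref{s7} contains the entropy argument for Theorem \ref{thm2}(ii).

\section{Preliminaries}\label{s3}

The phase portrait of \eqref{ode} goes back to \cite{Gud} and is described in detail in \cite{MRRS1}. We prove the facts that we need. We use the analytic normal forms of Poincar\'e and Dulac at a node \cite{Ar}, and the invariant manifold theorems \cite{HPS}.

\subsection{The sonic line}

Put
\[
w_*=\frac\ell{\ell+\sqrt d},\qquad w_5=\frac{\ell\lambda}{d+\ell}.
\]

\begin{lemma}\label{roots}
The quadratic $Q$ has two roots $w_2,w_3$, with $0\leq w_2<w_5<w_*<w_3\leq1$. If $\lambda=1$, then $w_2=0$ and $w_3=1$. If $\lambda>1$, then $w_e<w_2$ and $w_3<1$. As $\lambda\uparrow\lambda^*$, we have $w_2\to w_*$ and $w_3\to\sqrt d/(\sqrt d+1)>w_*$. Every sonic state with $B<1$ has $w>w_*$.
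\end{lemma}

\begin{proof}
We have $Q(0)=\ell(\lambda-1)$ and $Q(1)=\lambda-1$, and the leading coefficient is $d-1$. Since $d(w_5-w_e)=\ell(1-w_5)$,
\[
Q(w_5)=\ell\big(\sigma_5^2-(1-w_5)^2\big),\qquad\text{where }\ \sigma_5=\frac{\lambda\sqrt d}{d+\ell},\quad w_5+\sigma_5=\frac\lambda{\lambda^*}.
\]
Hence $Q(w_5)<0$. For $\lambda=\lambda^*$ we have $w_5=w_*$, which is then a root. The product of the roots shows that the other one is $\sqrt d/(\sqrt d+1)$, which exceeds $w_*$ because $\ell<d$. As $\partial_\lambda Q=w+\ell(1-w)>0$ on $[0,1]$, we get $Q(w_*)<0$ for $\lambda<\lambda^*$. This gives the ordering and the limits. For $\lambda>1$ we have $w_e<w_5$ and $Q(w_e)=w_e(\lambda-w_e)>0$, so $w_e<w_2$. Finally, $B=(1+\ell)(1-w)^2$ on the sonic line, and $(1+\ell)(1-w_*)^2>1$ is equivalent to $\ell<d-2\sqrt d$.
\end{proof}

Introduce a new parameter $\tau$ by $d\xi/d\tau=\Delta$. Then \eqref{ode} becomes the polynomial system
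\begin{equation}\label{poly}
\dot w=-yQ-d(w-w_e)\Delta,\qquad\dot\sigma=-\sigma\Big(\frac Q\ell+\Delta\Big),
\end{equation}
and
\begin{equation}\label{Ddot}
\dot\Delta=2\Big(y^2+\frac{\sigma^2}\ell\Big)Q+2\big(dy(w-w_e)+\sigma^2\big)\Delta.
\end{equation}

\begin{lemma}\label{oneway}
Suppose that a solution of \eqref{ode} tends to a sonic state $(\bar w,1-\bar w)$ as $\xi$ tends to a finite value $\bar\xi$. Then $Q(\bar w)\geq0$ if $\xi\downarrow\bar\xi$, and $Q(\bar w)\leq0$ if $\xi\uparrow\bar\xi$.
\end{lemma}

\begin{proof}
The positive function $\Delta^2$ tends to zero, while $(\Delta^2)'=2\dot\Delta\to2(\gamma+1)(1-\bar w)^2Q(\bar w)$ by \eqref{Ddot}.
\end{proof}

\subsection{Crossing the time $t=0$}

\begin{lemma}\label{cross}
Suppose that the profile for $t<0$ solves \eqref{ode}, has $\sigma>0$, and tends to $(0,0)$ as $\xi\to\infty$. Then the flow \eqref{ansatz} extends analytically to a region $|t|<\delta r^\lambda$. At $t=0$ it has the form \eqref{trace}, and for $t>0$ it is again of the form \eqref{ansatz}. As $\xi\to\infty$,
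\begin{equation}\label{asym}
e^{\lambda\xi}(w,\sigma)\to\lambda(-U,C)\ \text{ for }t<0,\qquad e^{\lambda\xi}(w,\sigma)\to\lambda(U,C)\ \text{ for }t>0.
\end{equation}
\end{lemma}

\begin{proof}
The linear part of \eqref{ode} at $(0,0)$ is $-\lambda I$, so the system is analytically linearizable there. Hence $(w,\sigma)=(W,S)(e^{-\lambda\xi})$, with $W,S$ analytic and vanishing at $0$. There is one trajectory for each direction of approach, and the line $\sigma=0$ is invariant; therefore $S'(0)>0$. With $\zeta=-t/r^\lambda$, the formulas
\[
u=\frac r{\lambda t}W(\zeta),\qquad c=-\frac r{\lambda t}S(\zeta)
\]
define the extension, which solves the equations by analyticity. We read off $\lambda U=-W'(0)$ and $\lambda C=S'(0)$.
\end{proof}

\subsection{Shocks}

For $t>0$, the velocity of the gas relative to a sphere $\xi=\text{const}$ is $-ry/(\lambda t)$. Thus the gas crosses it inward when $y>0$. The Rankine--Hugoniot conditions say that
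\[
j=\sigma^\ell y\qquad\text{and}\qquad \sigma^\ell y^2+\frac{\sigma^{\ell+2}}\gamma
\]
are continuous. The energy flux relative to the sphere is a positive multiple of $jB$. So, when $y>0$, \eqref{energy} holds across a jump if and only if
\begin{equation}\label{adm}
B_{\rm inner}\leq B_{\rm outer}.
\end{equation}

\begin{lemma}\label{hug}
Each supersonic state $(y,\sigma)$ is connected by the Rankine--Hugoniot conditions to a unique subsonic state $(\hat y,\hat\sigma)$, and $\hat B<B$. The map $(y,\sigma)\mapsto(\hat y,\hat\sigma)$ is continuous, and extends continuously to the sonic line as the identity. As $(y,\sigma)\to(1,0)$, we have $\hat\sigma\to0$ and $\hat\sigma^2/\hat y\to\gamma$.
\end{lemma}

\begin{proof}
Let $V=\sigma^{-\ell}$ and $P=V^{-\gamma}/\gamma$. For fixed $j$, the second conserved quantity is $f(V)=j^2V+P(V)$. This function is strictly convex and tends to $\infty$ at $0$ and at $\infty$. Its minimum is at the sonic state, and supersonic states lie to the right of it. This gives $\hat V<V$, its uniqueness, and continuity. Since $y=jV$ and $d(\ell\sigma^2/2)=V\,dP$,
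\[
\frac{\hat B-B}2=\int_P^{\hat P}V\,dP-(\hat P-P)\frac{V+\hat V}2<0,
\]
because $V$ is a strictly convex function of $P$.

If $(y,\sigma)\to(1,0)$, then $j\to0$. As $\hat y^{1+\ell}<j$, also $\hat y\to0$. Dividing $f(\hat V)=f(V)$ by $j$ gives
\[
\hat y+\frac{\hat\sigma^2}{\gamma\hat y}=y+\frac{\sigma^2}{\gamma y}\to1,
\]
and the last assertion follows.
\end{proof}

\section{Incoming flows}\label{s4}

An \emph{incoming profile of class $C^k$} is a solution of \eqref{ss} on $\R$, with $\sigma>0$, which tends to $(0,0)$ as $\xi\to\infty$ and for which \eqref{ansatz} defines a $C^k$ flow with $c>0$ on all of $\{t<0\}\times\R^d$. It determines $U$ and $C$ through Lemma \ref{cross}. Such profiles are obtained, as in \cite{MRRS1}, by joining two trajectories at a sonic node. We give the construction in full because the choice of the outer trajectory will matter.

\subsection{The sonic node}

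Let $P_2$ be the sonic state with $w=w_2$, and write $y_2=1-w_2$. It is an equilibrium of \eqref{poly}. Put $\beta=-Q'(w_2)>0$ and $\kappa=d(w_2-w_e)\geq0$. By \eqref{Ddot}, the linearization in the coordinates $(z,\Delta)$, where $z=w-w_2$, is
\[
\begin{pmatrix}y_2\beta&-\kappa\\ -(\gamma+1)y_2^2\beta&2y_2(\kappa+y_2)\end{pmatrix}.
\]
Its determinant is
\[
2y_2^2\beta\Big(y_2-\frac\kappa\ell\Big)=\frac{2(d+\ell)}\ell\,y_2^2\beta\,(w_5-w_2)>0.
\]
If $\lambda>1$, the off-diagonal entries have positive product. The eigenvalues $0<\mu_-<\mu_+$ are then real, and both diagonal entries lie strictly between them. If $\lambda=1$, then $\kappa=0$, $\mu_-=2$ and $\mu_+=d-1$. In either case
\[
\mu_-<y_2\beta,\qquad\mu_+>2y_2(\kappa+y_2).
\]
It follows that $\Delta\neq0$ on both eigenvectors, and that $z\Delta<0$ on the one belonging to $\mu_+$.

Let $\nu=\mu_+/\mu_-$. For $\lambda=1$ we have $\nu=(d-1)/2$. As $\lambda\uparrow\lambda^*$, Lemma \ref{roots} shows that the determinant tends to $0$ while the trace stays away from $0$, so $\nu\to\infty$. In the rest of this section we assume that
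\begin{equation}\label{nonres}
\lambda=1,\qquad\text{or}\qquad\lambda>1\ \text{ and }\ \nu\notin\mathbb N.
\end{equation}
Then there are analytic coordinates $(a,b)$ near $P_2$ in which
\begin{equation}\label{normal}
\dot a=\mu_-a,\qquad\dot b=\mu_+b,\qquad\Delta=a+b+O(a^2+b^2).
\end{equation}
For $\nu\notin\mathbb N$ this is Poincar\'e's theorem. If $\lambda=1$ and $\nu\in\mathbb N$, the Poincar\'e--Dulac normal form could contain a resonant term $a^\nu$. Such a term excludes analytic invariant curves tangent to the $a$-axis, and $\{w=0\}$ is one; so it is absent.

We call the trajectory of \eqref{poly} that begins along $\{a=0,\ b>0\}$ the \emph{strong branch}. Near $P_2$ it has $\Delta>0$ and $w<w_2$.

\subsection{Construction of the profiles}

\begin{proposition}\label{incoming}
Under \eqref{nonres}, there are incoming profiles of class $C^k$ for all integers $k<\nu$. Given a point of the strong branch, the profile can be chosen to pass arbitrarily close to it, at a place where it lies in the region $\mathcal U=\{w<w_2,\ 0<\sigma<y_2\}$; it then remains in $\mathcal U$.
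\end{proposition}

\begin{proof}
\emph{Step 1: the inner part.} If $\lambda=1$, we take $w=0$ and $\sigma=e^{-\xi}$ for $\xi<0$. This is the gas at rest, and it tends to $P_2$ from the subsonic side.

Let $\lambda>1$. In the variables $(w,Y)$, with $Y=\sigma^{-2}$, the system reads
\[
w'=-d(w-w_e)+\frac{yQY}{1-y^2Y},\qquad Y'=2Y-\frac{2QY^2}{\ell(1-y^2Y)}.
\]
The point $(w_e,0)$ is a saddle with eigenvalues $-d$ and $2$. On its unstable manifold, $w$ and $Y$ are analytic functions of $e^{2\xi}$, and
\[
w-w_e=\frac{(1-w_e)Q(w_e)}{d+2}\,Y+O(Y^2).
\]
The branch $Y>0$ therefore gives a flow that is analytic near $x=0$, with $c>0$. For $\xi$ near $-\infty$ it has $w'>0$ and $\sigma'<0$, so it lies in
\[
\Omega=\Big\{w_e<w<w_2,\quad y^2+\frac Q\ell<\sigma^2<y^2+\frac{yQ}{d(w-w_e)}\Big\}.
\]
The two bounds on $\sigma^2$ are strictly ordered, because $Q>0$ and $d(w-w_e)<\ell y$ for $w<w_2<w_5$. They meet at $P_2$. In $\Omega$ we have $w'>0$ and $\sigma'<0$. On the upper boundary $w'=0$ and $\sigma'<0$. On the lower boundary, which is the graph of a decreasing function of $w$, we have $\sigma'=0$ and $w'>0$. Hence the solution stays in $\Omega$ and is monotone. Apart from $P_2$, the closure of $\Omega$ contains no sonic state and no equilibrium. So the solution tends to $P_2$.

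In both cases the inner part approaches $P_2$ with $\Delta<0$ and $z\leq0$. It is thus not on the $b$-axis, and by \eqref{normal} it is a curve $b=C_-|a|^\nu$ with $a<0$.

\emph{Step 2: the outer part.} The states in $\mathcal U$ are supersonic and have $Q>0$, so $\sigma'/\sigma<-1$ there. Along a solution, $\Delta\geq y_2^2-\sigma^2$ is therefore bounded below. The line $w=w_2$ cannot be reached: on it $w'=-\kappa<0$ if $\lambda>1$, and it is invariant if $\lambda=1$. Moreover,
\[
w'=\frac{-wy(\lambda-w)+d(w-w_e)\sigma^2}{\Delta}
\]
is positive when $w$ is very negative. So a solution that enters $\mathcal U$ exists, and stays there, for all larger $\xi$, and $\sigma\to0$. Then $w'=-w(\lambda-w)/y+O(\sigma^2)$ forces $w\to0$.

The strong branch enters $\mathcal U$ at once, since $\dot\sigma<0$ on it. We take for the outer part the trajectory that begins as $b=C_+a^\nu$, $a>0$, with $C_+$ large. It has $\Delta>0$ near $P_2$, by \eqref{normal}, and it passes as close as we wish to any fixed point of the strong branch. In particular it enters $\mathcal U$.

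\emph{Step 3: the junction.} The curve $b=C_\pm|a|^\nu$, $\pm a\geq0$, is $C^k$ for $k<\nu$. Along it,
\[
\frac{d\xi}{da}=\frac{\Delta(a,b)}{\mu_-a}
\]
is a $C^{k-1}$ function of $a$, equal to $1/\mu_-$ at $a=0$. Thus both parts reach $P_2$ at finite values of $\xi$. After a translation in $\xi$ they form one $C^k$ solution of \eqref{ss}.
\end{proof}

\subsection{Outflow at the singular time}

\begin{proposition}\label{outflow}
If $\lambda>2$, every incoming profile of class $C^1$ satisfies
\[
2\lambda U=(\lambda-2)\int_\R e^{\lambda\xi}(w^2+\ell\sigma^2)\,d\xi>0.
\]
\end{proposition}

\begin{proof}
Integrate the second identity in \eqref{bern}. Regularity at the center makes $w$ and $e^\xi\sigma$ bounded as $\xi\to-\infty$, so $e^{\lambda\xi}(B-1)=O(e^{(\lambda-2)\xi})\to0$. As $\xi\to\infty$, $e^{\lambda\xi}(B-1)\to2\lambda U$ by \eqref{asym}.
\end{proof}

In large dimensions the outflow can exceed the escape speed.

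\begin{proposition}\label{fast}
For each $\gamma>1$ there is $d_0(\gamma)$ such that, for $d\geq d_0(\gamma)$, we have $\ell<d-2\sqrt d$, and for every $\lambda\in[1,\lambda^*)$ satisfying \eqref{nonres} the profile of Proposition \ref{incoming} can be chosen with $U>\ell C$.
\end{proposition}

\begin{proof}
Let $d\to\infty$ with $\ell$ fixed. Since $\lambda<\lambda^*\leq\sqrt d$ and $0\leq w_2<w_*$, the quantities $\lambda/d$, $w_e$ and $w_2$ tend to $0$ uniformly in $\lambda$. The polynomial field \eqref{poly}, divided by $d$, therefore converges to
\[
\dot w=w\sigma^2,\qquad\dot\sigma=\frac{wy\sigma}\ell,
\]
and $P_2\to(0,1)$. At $(0,1)$ the limit field has eigenvalues $0$ and $1$. The function $B$ is a first integral, and the half of the strong unstable manifold in $\{w<0\}$ is the arc of the ellipse $B=1+\ell$ that runs from $(0,1)$ to $(1-\sqrt{1+\ell},0)$. This arc meets the open set where
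\[
R\equiv w+\ell\sigma<0.
\]
Compact pieces of a strong unstable manifold depend continuously on the field. Hence, for large $d$ and all $\lambda$, the strong branch meets $\{R<0\}$. By Proposition \ref{incoming} we can choose the profile so that $R(\xi_1)<0$ at some $\xi_1$ beyond which it lies in $\mathcal U$.

Adding the two equations in \eqref{ss} gives
\[
(y-\sigma)R'=(w+\sigma-\lambda)R+(d-1)w\sigma.
\]
As long as $R<0$ we have $w<0$. Thus $R'\leq\theta R$, where
\[
\theta=\frac{w+\sigma-\lambda}{y-\sigma}=-\lambda+O(e^{-\lambda\xi}).
\]
So $R\exp(-\int_{\xi_1}^\xi\theta)$ is nonincreasing, and $\lim e^{\lambda\xi}R<0$. By \eqref{asym} this limit is $\lambda(\ell C-U)$.
\end{proof}

\section{Outgoing flows}\label{s5}

From now on the profiles are those for $t>0$. We will use that
\begin{equation}\label{integr}
(\ell+2)(\lambda-1)<d,
\end{equation}
which follows from $\lambda-1<(d-\sqrt d)/(\ell+\sqrt d)$ and $\sqrt d>2$.

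\subsection{A cavity is necessary}

\begin{proposition}\label{necessary}
Let $2<\lambda<\lambda^*$ and $U>0$. Every self-similar continuation of \eqref{trace} has $e^{\lambda\xi_*}\geq2\lambda U$.
\end{proposition}

\begin{proof}
By self-similarity, the enclosed mass satisfies $\lambda tM_t+rM_r=(d-\ell(\lambda-1))M$. The continuity equation in $\R^d$ gives $M_t=-r^{d-1}\rho u$. Hence
\[
r^d\rho\,y=(d-\ell(\lambda-1))M>0\qquad\text{for }\xi>\xi_*.
\]
Thus $y>0$, and \eqref{adm} holds at every jump. Together with \eqref{bern}, this shows that $e^{\lambda\xi}(1-B)$ is nonincreasing on $(\xi_*,\infty)$. Its limit at $\infty$ is $2\lambda U$. As $B\geq0$, we get $e^{\lambda\xi}\geq2\lambda U$ for all $\xi>\xi_*$.
\end{proof}

\subsection{The case $\lambda>2$}

We construct one trajectory from $\xi=\infty$ and one from the vacuum, and connect them through the Hugoniot map. This is the classical scheme for reflected shocks \cite{Gud,Laz,JLS,CCSV}. Here the function $B$ replaces the barrier curves of the recent works: by \eqref{bern},
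\begin{equation}\label{mono}
w>0\quad\text{and}\quad B'>0\qquad\text{wherever }B<1.
\end{equation}
Let $2<\lambda<\lambda^*$. Let $U>0$ and $C>0$ come from an incoming profile, and put $B_3=(1+\ell)(1-w_3)^2$.

\begin{lemma}\label{outer}
The solution for $t>0$ given by Lemma \ref{cross} extends to an interval $(\xi_0,\infty)$, with $\xi_0$ finite, on which it is supersonic and $B<1$. As $\xi\downarrow\xi_0$ it tends to a sonic state with $B=B_0$, where $0<B_0\leq B_3$.
\end{lemma}

\begin{proof}
For large $\xi$ the solution is supersonic, and $B<1$ because $U>0$. Let $(\xi_0,\infty)$ be the maximal interval on which both hold. As in Proposition \ref{necessary}, $e^{\lambda\xi}(1-B)\geq2\lambda U$, so $\xi_0$ is finite. By \eqref{mono}, $B$ decreases to a limit $B_0<1$ as $\xi\downarrow\xi_0$.

We claim that $\sigma$ is bounded below near $\xi_0$. On the line $w=w_3$ we have $w'=-d(w_3-w_e)<0$. So if $w\geq w_3$ at some point, then $w>w_3$ for all smaller $\xi$. There $Q>0$ and $\sigma'<0$, and the claim holds. Otherwise $1-w_3<y<1$ throughout. The second equation in \eqref{ss} reads
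\[
\big(\log(\sigma^\ell y)\big)'=\frac{(d+\ell)w-\ell\lambda}y.
\]
The right side is then bounded, and the claim holds again.

The solution leaves every compact subset of $\{0<\sigma<y,\ B<1\}$ as $\xi\downarrow\xi_0$, so it approaches the sonic line. Since $B\to B_0$, it converges to the unique sonic state with $B=B_0$, and $B_0>0$. At that state $w>w_*$ by Lemma \ref{roots}, and $Q\geq0$ by Lemma \ref{oneway}. Hence $w\geq w_3$, that is, $B_0\leq B_3$.
\end{proof}

\begin{lemma}\label{cavity}
There is a solution of \eqref{ode} on a bounded interval $(\xi_c,\xi_1)$ with the following properties. It is subsonic, and $B$ increases along it from $0$ to a value $B_1\leq1$. If $B_1<1$, it tends to a sonic state as $\xi\uparrow\xi_1$, and $B_1\geq B_3$. The functions $y$ and $Z=\sigma^2$ are analytic at $\xi_c$, vanish there, and satisfy
\begin{equation}\label{edge}
Z'(\xi_c)=\frac{2(\lambda-1)}\ell,\qquad\lim_{\xi\downarrow\xi_c}\frac Zy=K\equiv\frac{\gamma(\lambda-1)}{d-\ell(\lambda-1)}<\gamma.
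\end{equation}
\end{lemma}

\begin{proof}
Use the variables $(y,Z)$ and a parameter $s$ with $d\xi/ds=Z-y^2$. Then
\[
\frac{dy}{ds}=d(w-w_e)(Z-y^2)-yQ,\qquad\frac{dZ}{ds}=2Z\Big(\frac Q\ell-Z+y^2\Big).
\]
Since $Q(1)=\lambda-1$, the point $(0,0)$ is a saddle with eigenvalues $-(\lambda-1)$ and $2(\lambda-1)/\ell$. Its unstable manifold is an analytic graph $y=Z/K+O(Z^2)$. The inequality $K<\gamma$ follows from \eqref{integr}. On this graph
\[
\frac{dZ}{d\xi}=\frac{2Z}{Z-y^2}\Big(\frac Q\ell-Z+y^2\Big)
\]
is analytic in $Z$ and equals $2(\lambda-1)/\ell$ at $Z=0$. This gives the solution near $\xi_c$, where it is subsonic.

Let $(\xi_c,\xi_1)$ be the maximal interval on which it is subsonic with $B<1$. There $(1+\ell)y^2<1$, so $w$ is bounded below by a positive constant. By \eqref{bern}, so is $B'$. Thus $\xi_1$ is finite and $B\uparrow B_1\leq1$.

Suppose that $B_1<1$. Near $\xi_1$ the function $\sigma$ is bounded below, since $(1+\ell)\sigma^2>B$. Also $y'=d(w-w_e)+yQ/\Delta$ is positive when $y$ is small and $\sigma$ is bounded below, so $y$ is bounded below too. The solution must therefore tend to the sonic state with $B=B_1$. Lemma \ref{oneway} gives $Q\leq0$ there. Hence $w\leq w_3$ and $B_1\geq B_3$.
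\end{proof}

\begin{proposition}\label{match}
There is a self-similar continuation of \eqref{trace} which coincides with the solution of Lemma \ref{outer} for $\xi>\xi_s$, coincides with a translate of the solution of Lemma \ref{cavity} for $\xi_c<\xi<\xi_s$, and is vacuum for $\xi<\xi_c$. At $\xi_s$ it either has a Lax shock or is continuous.
\end{proposition}

\begin{proof}
By the two lemmas, $B_0\leq B_1$. If $B_0=B_1$, both solutions end at the same sonic state. We then translate the inner one so that $\xi_1=\xi_0$, and join them continuously.

Suppose that $B_0<B_1$. Along the inner solution, the ratio $y/\sigma$ is a continuous function $m(B)<1$ of $B\in(0,B_1)$. If $B_1<1$, then $m(B)\to1$ as $B\uparrow B_1$, and we set $m=1$ on $[B_1,1)$. Apply the map of Lemma \ref{hug} to the outer solution, and define
\[
F(\xi)=\frac{\hat y(\xi)}{\hat\sigma(\xi)}-m\big(\hat B(\xi)\big),\qquad\xi>\xi_0.
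\]
This is a continuous function, since $0<\hat B<B<1$. As $\xi\downarrow\xi_0$, we have $F\to1-m(B_0)>0$. As $\xi\to\infty$, Lemma \ref{hug} and \eqref{edge} give $\hat B\to0$ and
\[
\frac{\hat y}{\hat\sigma}\sim\frac1\gamma\sqrt{\hat B/\ell},\qquad m(\hat B)\sim\frac1K\sqrt{\hat B/\ell}.
\]
Since $K<\gamma$, we get $F<0$ for large $\xi$. Hence $F(\xi_s)=0$ for some $\xi_s$. There $m(\hat B)<1$, so $\hat B<B_1$. A state is determined by $B$ and $y/\sigma$, so $(\hat y,\hat\sigma)(\xi_s)$ lies on the inner solution. We translate that solution so that it passes through this state at $\xi_s$. The resulting jump satisfies the Rankine--Hugoniot conditions and \eqref{adm}. It is supersonic ahead and subsonic behind, which is the Lax condition.

At $\xi_c$ the density, the pressure and all fluxes tend to zero. The extension by vacuum is therefore an admissible weak solution.
\end{proof}

\subsection{The case $\lambda=1$}

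Here $Q=-(d-1)wy$, and \eqref{ansatz} reads $u=e^\xi w$, $c=e^\xi\sigma$ with $e^\xi=r/t$. Solutions of this kind are studied in \cite{ZZ,CL}. We need the following version.

\begin{proposition}\label{one}
Let $\lambda=1$ and $U>\ell C$. The solution for $t>0$ given by Lemma \ref{cross} extends to $r>a_0t$, where $a_0\geq U-\ell C$. There it is smooth, $u$ and $c$ are positive and increasing in $r$, and $(u,c)\to(a_0,0)$ as $r\downarrow a_0t$.
\end{proposition}

\begin{proof}
Let $(\xi_0,\infty)$ be the maximal interval on which the solution is supersonic. The line $w=0$ is invariant, so $w>0$. By \eqref{ode},
\[
\frac{u'}u=\frac{(d-1)\sigma^2}\Delta>0,\qquad\frac{c'}c=\frac{(d-1)wy}{\ell\Delta}>0,\qquad(u-\ell c)'=-\frac{(d-1)u\sigma}{y+\sigma}<0.
\]
Since $w<1$, it follows that $e^\xi>u>U-\ell C$. Thus $a_0=e^{\xi_0}\geq U-\ell C$. By monotonicity, $(w,\sigma)$ has a limit as $\xi\downarrow\xi_0$. This limit has $w>0$ and lies on the boundary of the supersonic region. It is not sonic, by Lemma \ref{oneway}, because $Q<0$ on $(0,1)$. So $\sigma\to0$. If $y$ had a positive limit, $c'/c$ would stay bounded and $c$ could not tend to zero. Hence $w\to1$.
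\end{proof}

\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}(i)}\label{s6}

\subsection{Existence}

For Theorem \ref{thm1}, recall that $\nu$ is continuous in $\lambda$ and tends to $\infty$ as $\lambda\uparrow\lambda^*$. We choose $\lambda\in(2,\lambda^*)$ with $\nu>k$ and $\nu\notin\mathbb N$, and take an incoming profile from Proposition \ref{incoming}.

For $k=\infty$ we use instead \cite[Theorem 2.2]{MRRS2}, which is proved in \cite{MRRS1}. It states that for $(d,\ell)=(5,\frac12),(6,1),(8,2),(9,2)$ there is a sequence $\lambda_n<\lambda^*$, tending to $\lambda^*$, such that \eqref{ss} with $\lambda=\lambda_n$ has a solution with $\sigma>0$ which defines a $C^\infty$ flow with positive density for $t<0$ and is $O(e^{-\lambda_n\xi})$ at infinity. These pairs satisfy \eqref{range}, and $\lambda_n>2$ for large $n$.

In either case $U>0$ by Proposition \ref{outflow}. Proposition \ref{match} continues the flow to $t>0$, and Proposition \ref{necessary} gives (iii). The radius of the cavity is $a(t)=e^{\xi_c}t^{1/\lambda}$. At $r=a(t)$ we have $w=1$, so $u=\dot a$, and \eqref{edge} gives
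\[
\partial_rc^2=\frac a{\lambda^2t^2}\cdot\frac{2(\lambda-1)}\ell=-(\gamma-1)\ddot a>0.
\]

For Theorem \ref{thm2}(i) we take $\lambda=1$ and an incoming profile with $U>\ell C$, given by Proposition \ref{fast}. It is of class $C^k$ for $k<\nu=(d-1)/2$. We continue it by Proposition \ref{one}, and by vacuum for $r\leq a_0t$.

Both flows are admissible weak solutions away from $(0,0)$. With $N=r+|t|^{1/\lambda}$, they satisfy $|u|+c\lesssim N^{1-\lambda}$ in the gas. By \eqref{integr}, the densities and fluxes in \eqref{euler} and \eqref{energy} are locally integrable. Multiply a test function by a cutoff that vanishes for $N\leq\epsilon$ and equals $1$ for $N\geq2\epsilon$. The transition region has volume $O(\epsilon^{d+\lambda})$, and the cutoff has time and space derivatives $O(\epsilon^{-\lambda})$ and $O(\epsilon^{-1})$. The resulting errors are $O(\epsilon^{d-(\ell+2)(\lambda-1)})$, which tends to zero. Hence the flows are admissible weak solutions on $\R\times\R^d$.

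It remains to modify them for large $r$. By Lemma \ref{cross}, if $T$ is small they are analytic, with $c>0$, for $|t|\leq T$ and $\frac14\leq r\leq3$. Let $\chi$ be a smooth radial cutoff, equal to $1$ for $r\leq1$ and to $0$ for $r\geq2$. At $t=-T$ we prescribe
\[
\chi\cdot(c,u)+(1-\chi)\cdot(1,0).
\]
These are non-vacuum data of class $C^k$. Their restriction to $r\geq\frac12$ has a smooth radial extension to $\R^d$ that is bounded in every $C^n$, with $c$ bounded below, uniformly as $T\to0$. The extension generates a smooth solution with positive density, on a time interval whose length does not depend on $T$ \cite{Majda}. If $T$ is small, finite speed of propagation shows that this solution agrees with the self-similar one for $|t|\leq T$ and $\frac23\leq r\leq\frac56$. We use the self-similar solution for $r\leq\frac34$ and the other one for $r\geq\frac34$. This proves Theorem \ref{thm1} and the existence part of Theorem \ref{thm2}(i).

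\subsection{Uniqueness}

We use the relative energy method \cite{Daf}, as applied to rarefaction waves with vacuum by Chen and Chen \cite{CC}. Let $(\bar\rho,\bar u)$ be the solution just constructed for $\lambda=1$, with enthalpy $\bar h$ and pressure $\bar p$. Inside the cavity we set $\bar u=x/t$. Then $\bar u$ and $\bar h$ are bounded, and continuous away from $(0,0)$. They belong to $W^{1,1}_{\rm loc}$, because near the origin they are homogeneous of degree zero and, for $t>0$, monotone in $r$. Almost everywhere,
\[
\bar u_t+\bar u\cdot\nabla\bar u+\nabla\bar h=0,\qquad\bar h_t+\bar u\cdot\nabla\bar h+(\gamma-1)\bar h\dv\bar u=0.
\]
Consequently $\bar p_t+\dv(\bar p\bar u)=-(\gamma-1)\bar p\dv\bar u$.

Let $(\rho,u)$ be any bounded admissible weak solution with the same data, and put
\[
\Pi=H(\rho)-\bar h\rho+\bar p,\qquad\E=\tfrac12\rho|u-\bar u|^2+\Pi.
\]
Here $\Pi=H(\rho)-H(\bar\rho)-H'(\bar\rho)(\rho-\bar\rho)$ is nonnegative and vanishes only if $\rho=\bar\rho$. To \eqref{energy} we add the momentum equation multiplied by $-\bar u$, the continuity equation multiplied by $\frac12|\bar u|^2-\bar h$, and the equation for $\bar p$. These multiplications are justified by mollification, since the multipliers are bounded and in $W^{1,1}_{\rm loc}$. The result is
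\begin{equation}\label{rel}
\E_t+\dv\big[\E u+(p-\bar p)(u-\bar u)\big]\leq-\rho\,\nabla\bar u:(u-\bar u)\otimes(u-\bar u)-(\gamma-1)\Pi\dv\bar u,
\end{equation}
with $\E=0$ at $t=-T$.

The flux is bounded by $\Lambda\E$ for some constant $\Lambda$. Indeed, for bounded states, $|p-\bar p|\lesssim\Pi$ when $\rho\leq\bar\rho/2$, and $|p-\bar p|^2\lesssim\rho\,\Pi$ when $\rho\geq\bar\rho/2$. We integrate \eqref{rel} over cones $|x|<L-\Lambda t$, with $L$ arbitrary.

For each $\epsilon>0$, $\nabla\bar u$ is bounded on $t\leq-\epsilon$. Gronwall's inequality therefore gives $\E=0$ for $t<0$. For $t>0$ and $r\leq\frac34$, the symmetric matrix $\nabla\bar u$ has eigenvalues $\partial_r\bar u$ and $\bar u/r$, which are nonnegative by Proposition \ref{one}. For $r\geq\frac34$ it is bounded. The right side of \eqref{rel} is thus at most a constant times $\E$ on all of $[-T,T]$. A second use of Gronwall's inequality gives $\E\equiv0$. Hence $\rho=\bar\rho$ and $\rho u=\bar\rho\bar u$, which completes the proof of Theorem \ref{thm2}(i).

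\section{Entropy argument}\label{s7}

We now prove Theorem \ref{thm2}(ii). By Proposition \ref{fast}, the profile in Section \ref{s6} can be chosen with $U>\ell C$. At $t=0$ we then have $u-\ell c=(U-\ell C)r^{1-\lambda}$ near the origin, and this tends to $+\infty$ as $r\to0$. It therefore suffices to prove the following.

\begin{proposition}
Suppose that $u-\ell c\geq b>0$ for $0<r\leq r_0$ at $t=0$. Then every radial entropy continuation has $\rho=0$ a.e.\ in $\{r<bt,\ 0<t<t_b\}$, for some $t_b>0$.
\end{proposition}

\begin{proof}
Take $\psi(v)=\big((b-v)_+\big)^2$ in \eqref{ent}. Then $\eta\geq0$, $|q|\leq(|u|+c)\eta$, and $\eta=0$ for $t=0$, $r\leq r_0$. The measure $\mu$ is even, $\psi$ is nonincreasing and $\psi'$ is nondecreasing. Hence
\begin{equation}\label{signs}
q-u\eta=\rho c\int s\,\psi(u+\ell cs)\,d\mu\leq0,\qquad\int s\,\psi'(u+\ell cs)\,d\mu\geq0.
\end{equation}
So the right side of \eqref{ent} is nonpositive where $u\geq0$. Where $u<0$, Jensen's inequality gives $\eta\geq\rho\psi(u)\geq b^2\rho$. Thus, on each compact subset of $[0,T')\times(0,\infty)$, the right side is at most a constant times $r^{d-1}\eta$.

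This constant is not controlled as $r\to0$. The point is that, by the first inequality in \eqref{signs}, the entropy $\eta$ can only move inward relative to the gas. We therefore cut off in the mass variable.

Let $\Lambda>0$ bound $|u|+c$ on $[0,T'/2]\times[r_0/2,r_0]$, and let
\[
t_b=\min\Big\{\frac{T'}2,\ \frac{r_0}{4\Lambda},\ \frac{r_0}{2b}\Big\}.
\]
Let $\chi\geq0$ be smooth and nonincreasing, equal to $1$ on $(-\infty,3r_0/4]$ and to $0$ on $[r_0,\infty)$. For $\epsilon>0$ set
\[
\varphi(t,r)=\chi(r+\Lambda t)\,\big(M(t,r)-\epsilon\big)_+,\qquad0\leq t\leq t_b.
\]
Since $M$ is continuous and $M(t,0)=0$, the support of $\varphi$ stays away from $r=0$. There $M$ is Lipschitz, so $\varphi$ may be used as a test function. The terms containing $\chi'$ are supported in $r_0/2\leq r\leq r_0$, where $\chi'(\Lambda\eta+q)\leq0$. The terms containing derivatives of $M$ have the sign of
\[
\eta M_t+qM_r=r^{d-1}\rho\,(q-u\eta)\leq0.
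\]
Consequently $I(t)=\int\varphi\,\eta\,r^{d-1}dr$ satisfies $I(t)\leq C_\epsilon\int_0^tI$ for a.e.\ $t\leq t_b$, and so it vanishes.

Let $\epsilon\to0$, and note that $\rho=0$ a.e.\ where $M=0$. We obtain $\eta=0$ a.e.\ for $t\leq t_b$ and $r\leq r_0/2$. By Jensen's inequality, $u\geq b$ a.e.\ in this region wherever $\rho>0$. Therefore
\[
M_t+bM_r=r^{d-1}\rho\,(b-u)\leq0.
\]
For $r<bt$ and $t<t_b$, integration along a line of slope $b$ gives $M(t,r)\leq M(t-r/b,0)=0$. This proves the proposition, and with it Theorem \ref{thm2}.
\end{proof}

\end{document}
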